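\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\Q{\mathbf{Q}}
\newcommand\E{\mathbf{E}}
\newcommand\F{\mathbf{F}}
\newcommand\Z{\mathbf{Z}}
\newcommand\N{\mathbf{N}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Converse theorems for multiple ergodic averages]{Converse theorems for the norm convergence of multiple ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The averages $\frac1N\sum_{n<N}f_1(T_1^nx)\cdots f_l(T_l^nx)$ converge in $L^2$ when the $T_i$ commute (Tao) or generate a nilpotent group (Walsh). They can diverge in every solvable group of exponential growth (Bergelson and Leibman). We prove two converse results that assume no solvability. First, we construct two transformations that generate a group of intermediate growth and whose double averages diverge. Second, we determine exactly where the finitary form of Tao's theorem is valid. It holds uniformly on a class of finite groups if and only if, for some fixed $q$ and $c$, the $q$-th powers in each group of the class generate a nilpotent group of class at most $c$. The same condition characterises uniform multiple recurrence. In particular, each of these properties characterises the virtually nilpotent groups among the finitely generated residually finite groups.
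\end{abstract}

\maketitle

\section{Introduction}

This paper asks how far the norm convergence theorem for multiple ergodic averages extends beyond commuting transformations. Our first result is that it does not extend to all groups of subexponential growth.

\begin{theorem}[Divergence in intermediate growth]\label{main}
There are invertible measure-preserving transformations $T,S$ of a probability space $(X,\mu)$ that generate a group of intermediate growth, and a measurable $f:X\to\{-1,1\}$, such that the sequence
$$\int_X\frac1N\sum_{n=0}^{N-1}f(T^nx)f(S^nx)\,d\mu(x)$$
has upper limit at least $0.98$ and lower limit at most $0.68$. In particular the double averages converge neither weakly, nor in norm, nor almost everywhere.
\end{theorem}

\begin{remark}
Growth is \emph{subexponential} if the ball of radius $n$ in a word metric has $e^{o(n)}$ elements. It is \emph{intermediate} if it is subexponential and not polynomial.
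\end{remark}

For commuting $T_1,\dots,T_l$ and bounded $f_i$, convergence of
\begin{equation}\label{avg}
\frac1N\sum_{n=0}^{N-1}f_1(T_1^nx)\cdots f_l(T_l^nx)
\end{equation}
in $L^2$ is due to Conze and Lesigne \cite{CL} for $l=2$ and to Tao \cite{tao} in general. A quantitative form appears in \cite{vd}. Bergelson and Leibman \cite{BL1} treated two transformations generating a nilpotent group, and Walsh \cite{walsh} treated any number. The matching recurrence theorem is due to Leibman \cite{leibman}. In view of Gromov's theorem \cite{gromov}, this covers every group of polynomial growth.

In the other direction, an example of Furstenberg \cite{furst} shows that convergence and recurrence can fail in a metabelian group. Bergelson and Leibman \cite{BL2} extended this to all finitely generated solvable groups of exponential growth. Among solvable groups, therefore, growth decides the matter. It is natural to ask whether growth is responsible in general, and what happens in the groups of intermediate growth discovered by Grigorchuk \cite{grig}; compare the discussion in \cite{berg}. The solvable examples give no help here, because a finitely generated solvable section of such a group is virtually nilpotent. Theorem \ref{main} answers the question for convergence.

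Polynomial growth is not necessary for convergence either, for a trivial reason: in a torsion group the terms of \eqref{avg} are periodic in $n$. This obstacle to a converse disappears when one passes to the finitary statement from which Tao deduced his theorem, because that statement is uniform in the transformations. Our second result determines exactly when it holds.

\begin{definition}[Finitary averages]
Write $\N=\{1,2,\dots\}$ and $[N]=\{0,\dots,N-1\}$, and let $\E_{n\in[N]}$ denote the average over $[N]$. Let $G$ be a finite group with the uniform probability measure. For $T_1,\dots,T_l\in G$ and $f_1,\dots,f_l:G\to\C$, put
$$A_N(x):=\E_{n\in[N]}\prod_{i=1}^lf_i(T_i^nx).$$
A class $\mathcal C$ of finite groups is \emph{$l$-metastable} if for every $F:\N\to\N$ and $\eps>0$ there is $M^*$ with the following property. For all $G\in\mathcal C$, all $T_i\in G$ and all $f_i$ bounded by $1$, some $1\le M\le M^*$ satisfies
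$$\|A_N-A_{N'}\|_{L^2(G)}\le\eps\qquad\text{whenever }M\le N,N'\le F(M).$$
\end{definition}

In this language, the finitary theorem of \cite{tao} amounts to saying that the finite abelian groups are $l$-metastable for every $l$.

\begin{theorem}[Range of validity of the finitary theorem]\label{main2}
For any class $\mathcal C$ of finite groups, the following are equivalent.
\begin{itemize}
\item[(i)] $\mathcal C$ is $2$-metastable.
\item[(ii)] $\mathcal C$ is $l$-metastable for every $l$.
\item[(iii)] There is $N$ such that, for all $G\in\mathcal C$, all $T,S\in G$ and every $4$-colouring of $G$, some pair $T^nx,S^nx$ with $x\in G$ and $1\le n\le N$ is monochromatic.
\item[(iv)] For all $l$ and $\delta>0$ there is $N$ such that, for all $G\in\mathcal C$ and $T_1,\dots,T_l\in G$, every subset of $G$ of density at least $\delta$ contains $x,T_1^nx,\dots,T_l^nx$ for some $x\in G$ and $1\le n\le N$.
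\item[(v)] There are $q,c\in\N$ such that, in every $G\in\mathcal C$, the $q$-th powers generate a nilpotent subgroup of class at most $c$.
\end{itemize}
\end{theorem}

\begin{corollary}[Converse to Walsh's theorem]\label{cor}
A finitely generated residually finite group is virtually nilpotent if and only if its finite quotients form a $2$-metastable class.
\end{corollary}

\begin{example}
The dihedral groups and the Heisenberg groups over $\Z/P\Z$ satisfy (v). The groups $\mathrm{SL}_2(\F_p)$ do not. Neither do the finite quotients of Grigorchuk's torsion group, although every individual average \eqref{avg} converges in that group.
\end{example}

\begin{remark}
Thus the case of two transformations forces all the others, and the uniform convergence and recurrence theorems hold on exactly the same classes. Up to passing to powers, neither goes beyond the nilpotent setting of \cite{walsh,leibman}.
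\end{remark}

Theorem \ref{main} comes from a group generated by the shift of $\Z$ and an involution that changes a sign at the origin. If the involution moved no point, this would be the lamplighter group, whose growth is exponential. We make it reflect the line locally at a very sparse sequence of scales, in a pattern copied from one of Grigorchuk's groups. The reflections cause most sign changes in any long word to cancel, which makes the growth subexponential. Between those scales they barely disturb a slowly varying function, and such functions can still detect the sign change. Counting sign changes is in the spirit of Erschler's work on germs \cite{ersch} and of the inverted orbits of Bartholdi and Erschler \cite{BE}. The use of slowly varying functions on a line is inspired by Juschenko and Monod \cite{JM}.

For Theorem \ref{main2} we show that (i) and (iii) each force every group element to satisfy a fixed polynomial equation on abelian sections. This step is a finitary version of the lacunary constructions in \cite{furst,BL2}. We then deduce (v) from that equation. Group-theoretic results of this type are due to Wilson \cite{wilson}, Shalev \cite{shalev}, Point \cite{point}, and Burns and Medvedev \cite{BM}, and we claim no novelty for the underlying principle. We prove the form that we need, using Zelmanov's work and the classification of finite simple groups.

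Finally, we say what is not proved. Our results do not bear on the question, raised in \cite{tao}, of almost everywhere convergence for commuting or nilpotent transformations; see \cite{mirek} for that problem. We also do not know whether multiple recurrence can fail in a group of subexponential growth.

\subsection{Organisation}
Section \ref{corr} derives (ii) and (iv) from (v). Section \ref{tame-sec} reduces the rest of Theorem \ref{main2} to two propositions, which are proved in Sections \ref{char-sec} and \ref{struct-sec}. Sections \ref{group-sec} and \ref{div-sec} prove Theorem \ref{main}, and can be read independently of Sections \ref{tame-sec}--\ref{struct-sec}. They rely on a contraction estimate proved in the appendix.

\section{The correspondence principle}\label{corr}

Suppose that invertible measure-preserving transformations $T_1,\dots,T_l$ of a probability space generate a nilpotent group. Then \eqref{avg} converges in $L^2$ for all bounded $f_i$ \cite{walsh}. Moreover, for every set $A$ of positive measure, $\mu(A\cap T_1^{-n}A\cap\dots\cap T_l^{-n}A)>0$ for some $n\ge1$ \cite{leibman}.

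Both statements remain true if we assume only that $T_1^q,\dots,T_l^q$ generate a nilpotent group. For the first, split $n$ into residue classes $r$ modulo $q$ and replace $f_i$ by $f_i\circ T_i^r$. For the second, take $n$ to be a multiple of $q$.

\begin{proof}[Proof that (v) implies (ii) and (iv)]
Suppose that (v) holds and that (ii) fails for some $l,F,\eps$. For each $j$, choose $G_j\in\mathcal C$, elements of $G_j$, and functions $f_{i,j}$ for which no $M\le j$ works. Let $\Phi$ be the free group on $T_1,\dots,T_l$, and let $\rho_j:\Phi\to G_j$ send the generators to the chosen elements. Let $\Phi^q$ be the subgroup generated by all $q$-th powers, and let $K$ be the $(c+1)$-st term of its lower central series. Then $K$ is normal in $\Phi$ and lies in the kernel of each $\rho_j$.

Let $X$ be the compact space of maps $\omega$ from $\Phi/K$ to the closed unit polydisc in $\C^l$, with the action $(g\omega)(h)=\omega(hg)$. Send $x\in G_j$ to the map $h\mapsto(f_{i,j}(\rho_j(h)x))_{i\le l}$. This pushes the uniform measure forward to an invariant measure $\mu_j$ on $X$. Let $\mu$ be a weak limit point of the $\mu_j$, and put $f_i(\omega)=\omega(1)_i$.

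Each function $|A_N-A_{N'}|^2$ is continuous on $X$. Hence for every $M$ there are $N,N'\in[M,F(M)]$ with $\|A_N-A_{N'}\|_{L^2(\mu)}\ge\eps$. But the $T_i^q$ generate a nilpotent group of transformations of $X$, so $A_N$ converges. This contradiction proves (ii).

For (iv), apply the same construction to the indicators of sets of density at least $\delta$ that contain no pattern with $n\le j$, using $\{0,1\}$-valued maps $\omega$. The clopen set $A=\{\omega(1)=1\}$ then has $\mu(A)\ge\delta$. It also has $\mu(A\cap T_1^{-n}A\cap\dots\cap T_l^{-n}A)=0$ for every $n\ge1$, which is impossible.
\end{proof}

Clearly (ii) implies (i). Also (iv) implies (iii), by taking the largest colour class. It remains to show that each of (i) and (iii) implies (v).

\section{Tame groups}\label{tame-sec}

\begin{definition}[Tameness]
Let $n\in\N$. A finite group $G$ is \emph{$n$-tame} if the following holds. Whenever $K\trianglelefteq H\le G$, the group $V=H/K$ is abelian, and $t\in G$ normalises both $H$ and $K$, we have
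$$(t^n-1)^n=0\quad\text{on }V.$$
Here $V$ is written additively and $t$ acts by $v\mapsto tvt^{-1}$.
\end{definition}

Subgroups and quotients of $n$-tame groups are $n$-tame.

\begin{proposition}[Oscillation]\label{osc}
Suppose there is no $n$ for which all groups in $\mathcal C$ are $n$-tame. Then there is $\zeta\in\C$ with $|\zeta|=1$ and $\operatorname{Re}\zeta\le-1/2$ having the following property. For every $N$ and all $z_1,\dots,z_N\in\{1,\zeta\}$, there are $G\in\mathcal C$, elements $T,S\in G$, and a function $f:G\to\C$ of modulus $1$, such that
$$|f(S^nx)-z_nf(T^nx)|\le\tfrac1{10}\qquad(x\in G,\ 1\le n\le N).$$
\end{proposition}

\begin{proposition}[Structure]\label{struct}
For every $n$ there are $q,c$ such that, in every $n$-tame finite group, the $q$-th powers generate a nilpotent subgroup of class at most $c$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main2} assuming these propositions]
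Suppose that (v) fails. By Proposition \ref{struct}, the hypothesis of Proposition \ref{osc} holds. Note that $|1-\zeta|\ge\sqrt3$.

First take every $z_n$ equal to $\zeta$. Colour $y\in G$ by the quarter of the unit circle that contains $f(y)$. Since $\sqrt3-\frac1{10}>\sqrt2$, the points $T^nx$ and $S^nx$ have different colours for all $1\le n\le N$. So (iii) fails.

Next, for $100^i\le n<100^{i+1}$, take $z_n=1$ if $i$ is even and $z_n=\zeta$ if $i$ is odd. Use $T_1=T$, $T_2=S$, $f_1=\bar f$ and $f_2=f$. Whenever $100^{i+1}\le N$, the function $A_{100^{i+1}}$ is everywhere within $0.12$ of $z_{100^i}$. Each interval $[M,10^4M]$ contains two consecutive powers of $100$ greater than $1$. As $N$ is arbitrary, (i) fails with $F(M)=10^4M$ and $\eps=1$.
\end{proof}

We shall use Zelmanov's solution of the restricted Burnside problem \cite{zel} several times, in the following form.
\begin{itemize}
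\item[(Z)] A finite $d$-generated group of exponent dividing $e$ has order bounded in terms of $d$ and $e$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\Gamma$ has a nilpotent normal subgroup of index $q$, then its finite quotients satisfy (v). Conversely, suppose that they satisfy (v). By (Z), each of them has a subgroup of class at most $c$ whose index is at most some fixed $B$. Let $\Gamma_0$ be the intersection of all subgroups of $\Gamma$ of index at most $B$. It has finite index because $\Gamma$ is finitely generated. Its image in every finite quotient of $\Gamma$ has class at most $c$. By residual finiteness, $\Gamma_0$ itself has class at most $c$.
\end{proof}

\section{Oscillating characters}\label{char-sec}

In this section we prove Proposition \ref{osc}. For each $j$, choose a group $G_j\in\mathcal C$ that is not $j!$-tame. Thus there are an abelian section $V_j=H_j/K_j$, an element $t_j$ normalising $H_j$ and $K_j$, and $a_j\in V_j$ with $(t_j^{j!}-1)^{j!}a_j\ne0$. Let
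$$I_j:=\{P\in\Z[t]:P(t_j)a_j=0\}.$$
After passing to a subsequence, the indicators of the $I_j$ converge pointwise to the indicator of an ideal $I$. We first construct the required character in the limit, and then transfer it to $V_j$.

\begin{lemma}[An expanding eigenvalue]
There are a local field $\mathbf K$ and $\tau\in\mathbf K$ with $|\tau|>1$ such that $P(\tau)=0$ for all $P\in I$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the multiplicative set generated by $t$ and the polynomials $t^m-1$, $m\ge1$. Each element of $\Sigma$ divides $t^j(t^{j!}-1)^{j!}$ for all large $j$. Since $t_j$ acts invertibly, $\Sigma$ is disjoint from $I$. Choose a prime ideal $\mathfrak p\supset I$ disjoint from $\Sigma$. The image $\tau$ of $t$ in the fraction field of $\Z[t]/\mathfrak p$ is neither zero nor a root of unity.

In characteristic $p$, it follows that $\tau$ is transcendental, and we take $\mathbf K=\F_p((1/\tau))$. If $\tau$ is transcendental over $\Q$, we embed $\Q(\tau)$ in $\R$ so that $\tau>1$. Otherwise $\Q(\tau)$ is a number field. By Kronecker's theorem it has a place at which $|\tau|>1$, and we complete at that place.
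\end{proof}

Fix a nontrivial continuous additive character $\psi$ of $\mathbf K$, and let $C$ be the closure of its image. This is a nontrivial closed subgroup of the circle, so it contains some $\zeta$ with $\operatorname{Re}\zeta\le-1/2$.

Choose $\rho$ so that $\psi$ maps the ball of radius $\rho$ about $0$ onto a $\frac1{40}$-dense subset of $C$. By translation, the same is true of every ball of radius $\rho$. Choose $\rho'>0$ so that $|\psi(y)-1|\le\frac1{40}$ whenever $|y|\le\rho'$. Finally, choose $k$ so large that $\Lambda:=|\tau^k|-1$ is at least $\max(2,2\rho/\rho')$. Put
$$Y_n(t):=1+t^k+\dots+t^{k(n-1)},\qquad y_n:=Y_n(\tau).$$
Since $y_1=1$ and $y_{n+1}=\tau^ky_n+1$, we have $|y_{n+1}|\ge\Lambda|y_n|$.

Given $z_1,\dots,z_N\in\{1,\zeta\}$, set $\xi_0=0$ and choose $\xi_1,\dots,\xi_N\in\mathbf K$ successively so that
$$|\xi_n-\xi_{n-1}|\le\rho/|y_n|,\qquad|\psi(\xi_ny_n)-z_n|\le\tfrac1{40}.$$
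Then $|\xi_Ny_n-\xi_ny_n|\le2\rho/\Lambda\le\rho'$. Hence the point $w=(\psi(\xi_Ny_n))_{n\le N}$ of the $N$-torus is within $\frac1{20}$ of $(z_n)_{n\le N}$ in each coordinate.

Now let $\mathcal L_j=\{m\in\Z^N:\sum m_nY_n\in I_j\}$, and define $\mathcal L$ in the same way from $I$. The Haar probability measure on the annihilator $\mathcal L_j^\perp$ has Fourier transform $1_{\mathcal L_j}$, which converges pointwise to $1_{\mathcal L}$. So these measures converge weakly to the Haar measure on $\mathcal L^\perp$. By the lemma, $w\in\mathcal L^\perp$. Therefore, for large $j$, some point of $\mathcal L_j^\perp$ is within $\frac1{20}$ of $w$ in each coordinate.

That point is a character of $\Z^N/\mathcal L_j$, which is the subgroup of $V_j$ generated by the elements $Y_n(t_j)a_j$. Extend it to a character $\chi$ of $V_j$. Then
$$|\chi(Y_n(t_j)a_j)-z_n|\le\tfrac1{10}\qquad(1\le n\le N).$$

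View $\chi$ as a character of $H_j$. Using representatives of the right cosets of $H_j$, define $f:G_j\to\C$ of modulus $1$ with $f(hx)=\chi(h)f(x)$ for all $h\in H_j$ and $x\in G_j$. Lift $a_j$ to $a\in H_j$, and take $T=t_j^k$ and $S=aT$. Then
$$S^nT^{-n}=a\,(TaT^{-1})\cdots(T^{n-1}aT^{1-n})$$
lies in $H_j$ and represents $Y_n(t_j)a_j$. Thus $f(S^nx)=\chi(Y_n(t_j)a_j)f(T^nx)$, and Proposition \ref{osc} follows.\hfill$\square$

\section{The structure of tame groups}\label{struct-sec}

We now prove Proposition \ref{struct}. Besides (Z) and textbook facts on finite groups \cite{gor}, we use three known results.
\begin{itemize}
\item[(S)] For each $m$, all but finitely many non-abelian finite simple groups have a section isomorphic to $A_k$, $\mathrm{PSL}_2(k)$ or $\mathrm{Sz}(k)$ for some $k\ge m$. This is a standard consequence of the classification; see \cite{jones}.
\item[(K)] A $d$-generated Lie algebra over $\Q$ in which $(\operatorname{ad}y)^m=0$ for all $y$ is nilpotent, of class bounded in terms of $d$ and $m$ (Kostrikin \cite{kos}).
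\item[(P)] Suppose that a finite group satisfies a law $w(x,y)=w'(x,y)$, where $w,w'$ are distinct positive words of length at most $m$. Then it has a nilpotent normal subgroup whose class, and the exponent of whose quotient, are bounded in terms of $m$ (Burns, Macedo\'nska and Medvedev \cite{BMM}).
\end{itemize}

\begin{lemma}[Reduction to the Fitting subgroup]\label{fit}
There is $e=e(n)$ such that, in every $n$-tame finite group $G$, every $e$-th power lies in the Fitting subgroup.
\end{lemma}

\begin{proof}
We first bound the simple sections of $G$. For odd $m\le k/3$, the group $A_k$ contains the wreath product of a group of order $3$ by a cyclic group of order $m$. A generator of the latter has minimal polynomial of degree $m$ on the base group, so tameness forces $m\le n^2$. In $\mathrm{PSL}_2(k)$ and $\mathrm{Sz}(k)$, a cyclic torus acts on a copy of $\F_k$ by a group of scalars of index at most $2$ in $\F_k^\times$. So tameness forces $k-1\mid2n$. By (S), every non-abelian simple section of $G$ has order at most some $s=s(n)$, and we may assume $s\ge n$.

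The Fitting subgroup is the intersection of the centralisers of the chief factors. It therefore suffices to find a power, depending only on $n$, of each $t\in G$ that centralises a given chief factor.

Suppose first that the factor is a product $S_1\times\dots\times S_k$ of non-abelian simple groups. Let $m$ be the length of the orbit of some $S_i$ under $t$. The automorphism $t^m$ of $S_i$ preserves a nontrivial abelian subgroup $A$. Indeed, if it fixes a nontrivial element, take the cyclic group generated by that element. If it does not, then it preserves a Sylow subgroup for each prime, and we take the centre of a nontrivial one. The product of the $m$ conjugates of $A$ by $1,t,\dots,t^{m-1}$ is abelian and $t$-invariant. No monic polynomial in $t$ of degree less than $m$ annihilates it. Hence $m\le n^2$, and $t^{(n^2)!\,s!}$ centralises the factor.

Now suppose that the factor is an $\F_p$-vector space $V$, and let $\bar G$ be the image of $G$ in $\mathrm{GL}(V)$. If $p\le s$, then $t^{np^n}-1=(t^n-1)^{p^n}=0$ on $V$, and we are done.

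If $p>s$, we claim that $p\nmid|\bar G|$. Suppose that $x\in\bar G$ has order $p$. The group $\bar G$ is $p$-solvable, and $O_p(\bar G)=1$ because $V$ is faithful and irreducible. So $O_{p'}(\bar G)$ contains its centraliser, and $x$ acts nontrivially on it. By coprime action, $x$ acts nontrivially on some $x$-invariant Sylow subgroup of $O_{p'}(\bar G)$, and hence on the Frattini quotient of that subgroup. This last action is semisimple, so tameness gives $x^n=1$ there. That is impossible, since $p>n$.

This proves the claim. Consequently every $t$ acts semisimply on $V$, and tameness gives $t^n=1$ on $V$.
\end{proof}

\begin{lemma}[Uniform unipotence]\label{module}
Let $\Phi$ be a free group of finite rank $d$, and let $n\in\N$. There are $c\in\N$ and a normal subgroup $\Phi_0$ of finite index with the following property. Suppose that $\Phi$ acts through a finite $p$-group on a finite abelian $p$-group $V$, for any prime $p$, and that $(x^n-1)^n=0$ on $V$ for all $x\in\Phi$. Then
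$$(x_1-1)\cdots(x_c-1)=0\quad\text{on }V\qquad(x_1,\dots,x_c\in\Phi_0).$$
\end{lemma}

\begin{proof}
We first treat all but finitely many primes. Let $R$ be the quotient of $\Z[\Phi]$ by the ideal generated by all $(x-1)^n$, and let $J$ be the image in $R$ of the augmentation ideal. In the finite-dimensional algebra $R_k=(R/J^k)\otimes\Q$, the logarithms of the generators of $\Phi$ generate a Lie algebra $\mathfrak g$. The image of $\Phi$ is Zariski dense in $\exp\mathfrak g$. Thus every $y\in\mathfrak g$ satisfies $(e^y-1)^n=0$, so $y^n=0$, and so $(\operatorname{ad}y)^{2n-1}=0$.

By (K), $\dim\mathfrak g\le D$ for some $D$ independent of $k$. The algebra $R_k$ is spanned by the ordered monomials in a basis of $\mathfrak g$ with all exponents less than $n$. Hence $\dim R_k\le n^D$ for all $k$. It follows that the finitely generated abelian group $J^c/J^{c+1}$ is finite for some $c$; let $m$ be its order.

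Suppose that $p\nmid mn$. Then every $x\in\Phi$ acts on $V$ as an $n$-th power, so $V$ is an $R$-module. The $p$-group $J^cV/J^{c+1}V$ is killed by $m$, so it vanishes. Since $J$ acts nilpotently on $V$, we obtain $J^cV=0$.

It remains to treat a single prime $p$, since we can then intersect finitely many subgroups $\Phi_0$ and take the largest $c$. For each admissible $V$, let $R_V$ be the image of $\Z[\Phi]$ in $\operatorname{End}(V)$. In $R_V/pR_V$ we have $x^{np^n}=1$ for all $x\in\Phi$. By (Z), the image of $\Phi$ in this ring has order at most some $B$ independent of $V$. So $R_V$ is generated by $B$ elements as an abelian group.

Admissible modules are closed under direct sums, so the rings $R_V$ form an inverse system. Its limit $\mathcal R$ is generated by $B$ elements as a $\Z_p$-module, and $(x^n-1)^n=0$ in $\mathcal R$ for all $x\in\Phi$. Choose $a\ge2$ so that $p^a\mathcal R$ is torsion-free. Let $\Phi_0$ consist of the elements of $\Phi$ that are congruent to $1$ modulo $p^a\mathcal R$.

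The eigenvalues of an element of $\Phi_0$ on $\mathcal R\otimes\Q_p$ are roots of unity congruent to $1$ modulo $p^2$, so they all equal $1$. By Kolchin's theorem, any product $(x_1-1)\cdots(x_B-1)$ with $x_i\in\Phi_0$ vanishes in $\mathcal R\otimes\Q_p$. It is therefore a torsion element of $p^a\mathcal R$, and so it is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{struct}]
Let $G$ be $n$-tame, and assume first that $G$ has two generators. By Lemma \ref{fit} and (Z), its Fitting subgroup $H$ has bounded index. So $H$ is a quotient of a free group $\Phi$ whose rank depends only on $n$. Take $\Phi_0$ and $c$ from Lemma \ref{module}.

Let $P$ be a Sylow subgroup of $H$, regarded as a quotient of $H$, and let $P_0$ be the image of $\Phi_0$ in $P$. Write $\gamma_i$ for the terms of the lower central series of $P_0$. The section $\gamma_{c+1}/\gamma_{2c+2}$ is abelian and is normalised by $P$. By tameness, Lemma \ref{module} applies to it and gives $\gamma_{2c+1}\subset\gamma_{2c+2}$. Hence $P_0$ has class at most $2c$.

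The image of $\Phi_0$ in $H$ therefore has class at most $2c$. It contains all $q_0$-th powers of elements of $G$, where $q_0=e(n)[\Phi:\Phi_0]$.

Now let $G$ be any $n$-tame group. Define words by $w_0=x$, $w_0'=y$, $w_{i+1}=w_iw_i'$ and $w_{i+1}'=w_i'w_i$. Every group of class at most $i$ satisfies Mal'cev's law $w_i=w_i'$. Applying the first part to the two-generator subgroups of $G$, we see that $G$ satisfies the positive law
$$w_{2c}(x^{q_0},y^{q_0})=w_{2c}'(x^{q_0},y^{q_0}),$$
whose length depends only on $n$. The proposition follows from (P).
\end{proof}

This completes the proof of Theorem \ref{main2}.

\section{A group of subexponential growth}\label{group-sec}

We turn to Theorem \ref{main}.

\begin{definition}[Signed permutations]
A \emph{signed permutation} of $\Z$ is a bijection of $\Z\times\{\pm1\}$ of the form
$$g(m,\sigma)=(\bar gm,\ \epsilon_g(m)\sigma).$$
We write $\nu(g)$ for the number of $m$ with $\epsilon_g(m)=-1$.
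\end{definition}

Let $T$ be the shift $m\mapsto m+1$, with all signs positive. Let $b$ be the involution given by
$$\bar bm=\begin{cases}-m&\text{if $m$ is a power of $4$ times an odd integer},\\ m&\text{otherwise},\end{cases}$$
with $\epsilon_b(m)=-1$ only for $m=0$. Here $4^0=1$ counts as a power of $4$. Let $\nu^*(W)$ be the largest value of $\nu(g)$ over all words $g$ of length at most $W$ in $T^{\pm1}$ and $b$. We prove the following in the appendix.

\begin{lemma}[Cancellation of signs]\label{cancel}
We have $\nu^*(W)=o(W)$ as $W\to\infty$.
\end{lemma}

The involution $b$ moves too many points too far for our purposes, so we use only finite pieces of it. Let $P_1,P_2,\dots$ be integers with $P_j>2j$, to be chosen in the next section, and put
$$\Omega_j=\{-j,\dots,P_j-j-1\}.$$
Every integer can be written uniquely as $P_jq+x$ with $x\in\Omega_j$. Define $\bar u_j(0)=0$ and, at nonzero integers,
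\begin{equation}\label{udef}
\bar u_j(P_jq+x)=\begin{cases}P_j\,\bar u_{j+1}(q)&\text{if }x=0,\\ P_jq+\bar bx&\text{if }0<|x|\le j,\\ P_jq+x&\text{otherwise.}\end{cases}
\end{equation}
The recursion terminates at every nonzero integer, and it defines involutions $\bar u_j$ of $\Z$. Let $u_j$ be the signed permutation that acts as $\bar u_j$ and has a negative sign only at $0$. Then $u_j^2=1$. Put $\Gamma_j=\langle T,u_j\rangle$.

\begin{proposition}[Growth]\label{growth}
For every choice of the $P_j$, the group $\Gamma_1$ has subexponential growth.
\end{proposition}

\begin{proof}
Let $v_j(n)$ be the number of elements of $\Gamma_j$ of length at most $n$ in $T^{\pm1},u_j$, and let $\beta_j=\lim_n\frac1n\log v_j(n)$. Fix $j$ and write $P=P_j$.

Identify $(Pq+x,\sigma)$ with the pair $(x,z)$, where $x\in\Omega_j$ and $z=(q,\sigma)$. Every $g\in\Gamma_j$ then acts as
$$(x,z)\mapsto(g^\flat x,\ g_xz),$$
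where $g^\flat$ is a permutation of $\Omega_j$ and the \emph{sections} $g_x$ lie in $\Gamma_{j+1}$. Indeed, $T$ rotates $\Omega_j$, and its only nontrivial section is $T$, at the step from $P-j-1$ to $-j$. Likewise, $u_j^\flat$ agrees with $\bar b$ on $[-j,j]$ and fixes the rest of $\Omega_j$, and the only nontrivial section of $u_j$ is $u_{j+1}$, at $x=0$.

Sections multiply according to the rule $(gh)_x=g_{h^\flat x}h_x$. So a word of length $n$ gives rise to $P$ section words of total length $n$. An element is determined by its permutation and its sections. Thus for any $\beta>\beta_{j+1}$ we have $v_j(n)\le C(n+1)^Pe^{\beta n}$, with $C$ independent of $n$. Consequently
\begin{equation}\label{mono}
\beta_j\le\beta_{j+1}.
\end{equation}

We now bound $\beta_j$ directly. Cut a word of length at most $n$ into at most $\lceil n/j\rceil$ blocks of length at most $j$. Fix one block, and follow a point $x\in\Omega_j$ through it.

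If the trajectory is never at $0$ when $u_j$ is applied, then the section of the block at $x$ is a power of $T$. Otherwise the whole trajectory stays in $[-(j-1),j-1]$, because on this interval each letter changes the absolute value by at most $1$. It therefore never wraps around $\Omega_j$, and it coincides with the trajectory of $x$ in $\Z$ under the block with $u_j$ replaced by $b$. The section is then $u_{j+1}^k$, where $k$ is the number of times that $b$ is applied at $0$. This number is odd exactly when the modified block has a negative sign at $x$. That happens for at most $\nu^*(j)$ values of $x$.

Since $u_{j+1}^2=1$, the $P$ sections of the whole word can be written using at most $m:=\lceil n/j\rceil\nu^*(j)$ letters $u_{j+1}$ and at most $n$ letters $T^{\pm1}$ in total. They are specified by the number of letters $u_{j+1}$ in each, together with at most $m+P$ exponents of $T$ whose absolute values sum to at most $n$. Therefore
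$$v_j(n)\le P!\,(m+1)^P\,2^{m+P}\binom{n+m+P}{m+P}.$$
Put $\eta_j=\nu^*(j)/j$, and let $n\to\infty$. We obtain
$$\beta_j\le\eta_j\log\frac{2e(1+\eta_j)}{\eta_j}.$$
By Lemma \ref{cancel}, the right-hand side tends to $0$ as $j\to\infty$. Together with \eqref{mono}, this gives $\beta_1=0$.
\end{proof}

\section{The divergent averages}\label{div-sec}

We now choose the parameters. Set $Q_0=1$, and for $j\ge1$ put
$$D_j=2jQ_{j-1},\qquad L_j=2^{j+20}D_j^2,\qquad Q_j=2^{j+10}L_j,\qquad P_j=Q_j/Q_{j-1}.$$
Then $P_j$ is an integer greater than $2j$, and $Q_j=P_1\cdots P_j$. Write $u=u_1$ and $\Gamma=\Gamma_1$, and put $S=uTu$. From \eqref{udef}, the map $\bar u$ preserves $Q_j\Z$, and
\begin{equation}\label{disp}
|\bar um-m|\le D_j\qquad\text{whenever }Q_j\nmid m.
\end{equation}

Let $\pi$ be the orthogonal representation of $\Gamma$ on the real space $\ell^2(\Z)$ defined by
$$(\pi(g)\theta)(\bar gm)=\epsilon_g(m)\theta(m).$$
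Let $\theta_j$ vanish outside $(L_j,4L_j)$, equal $1$ on $[2L_j,3L_j]$, and be linear on the two remaining intervals. For $g\in\Gamma$, define
$$\|g\|:=\Big(\sum_{j\ge1}\|\pi(g)\theta_j-\theta_j\|_{\ell^2}^2\Big)^{1/2}\in[0,\infty].$$
This quantity is subadditive and symmetric under inversion. Also $\|T\|^2=\sum_j2/L_j$ is finite. Call an integer $n$ \emph{good} if, for every $j$, the function $\theta_j$ vanishes on $n+Q_j\Z$.

\begin{lemma}[Detecting the sign change]\label{detect}
If $n$ is good, then $\|T^nuT^{-n}\|\le1/400$. If $n\in[2L_j,3L_j]$ for some $j$, then $\|T^nuT^{-n}\|\ge2$.
\end{lemma}

\begin{proof}
Put $\tau_j(m)=\theta_j(m+n)$, so that $\|T^nuT^{-n}\|^2=\sum_j\|\pi(u)\tau_j-\tau_j\|_{\ell^2}^2$.

If $n$ is good, then $\tau_j$ and $\pi(u)\tau_j$ both vanish on $Q_j\Z$. Elsewhere they differ by at most $D_j/L_j$, by \eqref{disp}, and they differ at no more than $6L_j$ points. So the sum is at most
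$$\sum_j6D_j^2/L_j=6\cdot2^{-20}<400^{-2}.$$
If $n\in[2L_j,3L_j]$, then $\pi(u)\tau_j-\tau_j$ takes the value $-2$ at the origin.
\end{proof}

Since $0$ is good, we have $\|u\|\le1/400$. Hence $\|g\|$ is finite for every $g\in\Gamma$. The vectors $B(g)=(\pi(g)\theta_j-\theta_j)_j$ therefore lie in a Hilbert space, and $\|B(g)-B(h)\|=\|g^{-1}h\|$. The Gaussian kernel on a Hilbert space is positive definite. So there is a centred Gaussian measure $\mu$ on $X=\R^\Gamma$ with covariance
$$\int_X x_gx_h\,d\mu(x)=\exp(-\|g^{-1}h\|^2).$$
It is invariant under the action $(gx)_h=x_{g^{-1}h}$.

Let $f(x)$ be the sign of the coordinate of $x$ at the identity. Two standard Gaussians with correlation $\rho$ have signs with correlation $\frac2\pi\arcsin\rho$. Thus
$$\kappa(n):=\int_Xf(T^nx)f(S^nx)\,d\mu(x)=\frac2\pi\arcsin\exp(-\|T^nS^{-n}\|^2)\in[0,1].$$
Now $T^nS^{-n}=(T^nuT^{-n})u$. By Lemma \ref{detect} and subadditivity,
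$$\kappa(n)\ge0.99\quad\text{for good }n,\qquad\kappa(n)\le0.02\quad\text{for }n\in[2L_j,3L_j].$$
The second estimate gives
$$\E_{n\in[3L_j]}\kappa(n)\le0.68.$$

Next we count the integers $n\in[L_j]$ that are not good. If $i\ge j$, then $\theta_i$ vanishes on $n+Q_i\Z$ for all such $n$. If $i<j$, then $Q_i$ divides $L_j$. So the proportion of $n\in[L_j]$ for which $n+Q_i\Z$ meets the support of $\theta_i$ is at most $3L_i/Q_i=3\cdot2^{-i-10}$. In total, a proportion of at most $3/1024$ of $[L_j]$ is not good. Hence
$$\E_{n\in[L_j]}\kappa(n)\ge0.98.$$

The group of transformations generated by $T$ and $S$ is a quotient of a subgroup of $\Gamma$. By Proposition \ref{growth}, it has subexponential growth. If its growth were polynomial, it would be virtually nilpotent by Gromov's theorem, and the averages would converge by the remarks at the start of Section \ref{corr}. So its growth is intermediate, and Theorem \ref{main} is proved.\hfill$\square$

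\appendix

\section{A contraction estimate}

Here we prove Lemma \ref{cancel}. The argument is Grigorchuk's contraction argument \cite{grig}, applied to the non-torsion group studied in \cite{ersch} and written in coordinates on $\Z$.

Let $a$ and $r$ be the reflections $m\mapsto-m-1$ and $m\mapsto-m$, with all signs positive. Then $T=ra$. Put $b'=rb$. The set $\{1,r,b,b'\}$ is a Klein four-group, and we call $r,b,b'$ the \emph{directed} letters. A word in $a,r,b,b'$ is \emph{reduced} if the letter $a$ alternates with directed letters. We write $|w|$ for the number of directed letters in $w$, and $|w|_b,|w|_{b'}$ for the numbers of letters $b,b'$. Each letter $b$ or $b'$ changes the sign on exactly one trajectory, so
\begin{equation}\label{nub}
\nu(w)\le|w|_b+|w|_{b'}.
\end{equation}

Split $\Z$ into the even integers $2y$ and the odd integers $-2y-1$, and identify each half with $\Z$ by means of $y$. The letter $a$ exchanges the halves and leaves $y$ unchanged. The directed letters preserve the halves, and act on the even and odd halves respectively as
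$$r=(r,a),\qquad b=(b',a),\qquad b'=(b,1).$$
These identities include the signs. Following the two halves through a reduced word $w$ thus produces two section words. Each directed letter of $w$ contributes a directed letter to exactly one of them. Reduce the section words by multiplying adjacent directed letters and deleting pairs $aa$, and call the results $w_0,w_1$. Then
$$\nu(w)=\nu(w_0)+\nu(w_1),\qquad\lambda:=|w|-|w_0|-|w_1|\ge0.$$

Consider a letter $b'$ of $w$ that is neither the first nor the last directed letter. Its two directed neighbours contribute adjacent directed letters to one of the section words. Hence
$$\lambda\ge|w|_{b'}-2.$$
Each letter $b$ of $w$ contributes a letter $b'$. Each multiplication in the reduction removes at least one directed letter and destroys at most two letters $b'$. Hence
$$|w_0|_{b'}+|w_1|_{b'}\ge|w|_b-2\lambda.$$

Now repeat the construction for $w_0$ and $w_1$. This gives four reduced words $w_{ij}$, with a further total loss of $\lambda'\ge|w|_b-2\lambda-4$ directed letters. By \eqref{nub}, we have $3\lambda+\lambda'\ge\nu(w)-6$. Therefore
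$$|w|\ge\sum_{i,j}|w_{ij}|+\tfrac13\nu(w)-2,\qquad\nu(w)=\sum_{i,j}\nu(w_{ij}).$$
Iterating $k$ times gives $|w|\ge\frac k3\nu(w)-4^k$.

A word of length at most $W$ in $T^{\pm1}$ and $b$ is equal to a reduced word with $|w|\le W$. So $\nu^*(W)\le3(W+4^k)/k$ for every $k$, which proves Lemma \ref{cancel}.\hfill$\square$

\end{document}
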